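\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}{\mathsf P}
\newcommand{\sS}{\mathscr S}

\begin{document}
\title{The Fractal Boundary of Planar\\ Branching Internal Diffusion Limited Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Branching Internal Diffusion Limited Aggregation grows a cluster by releasing critical branching random walks from the origin and letting particles settle at empty sites. Asselah, Silvestri and Taggi, who introduced it, showed that in the plane it does not converge to a disc. We prove that the planar cluster has a fractal boundary. A cluster of radius $n$ has between $n^{1+\delta}$ and $n^{2-\delta}$ boundary sites, and every scaling limit of the boundary is a random set of Hausdorff dimension strictly between $1$ and $2$. The growth exponents of the mean perimeter are not universal: they tend to $1$ as the offspring variance tends to zero, and to $4-2\sqrt2$ as it tends to infinity.
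\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Internal Diffusion Limited Aggregation (IDLA) grows a subset of $\Z^d$ by sending random walks from the origin, one after the other, and stopping each at the first empty site it meets. It goes back to Meakin and Deutch \cite{MD} and to Diaconis and Fulton \cite{DF}. Its clusters are very regular. Lawler, Bramson and Griffeath \cite{LBG} proved that they converge to Euclidean balls, and in the plane the boundary stays within logarithmic distance of a circle \cite{AG,JLS}. Fractal shapes are expected when the walks come from outside the cluster, and there they have resisted proof.

Asselah, Silvestri and Taggi \cite{AST} recently replaced the walks of IDLA by critical Branching Random Walks (BRWs). In their model, called BIDLA, a particle which arrives at an empty site settles there. Every other particle is replaced by a random number of children, each of which takes a simple random walk step. We write $A(t)$ for the set of occupied sites after $t$ particles have been released from the origin. They proved a spherical shape theorem for $d\ge3$, and showed that for $d\le2$ the cluster is infinitely often far from every ball. This leaves open what the planar cluster looks like. In particular, they ask whether deterministic shapes other than the disc can be ruled out.

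We show that the planar boundary is rough at every scale, and that the degree of roughness depends on the variance of the offspring law. Thus an arbitrarily small amount of critical branching turns the smooth interface of planar IDLA into a fractal.

\subsection{Statement of results}
Throughout, $d=2$ and the offspring law $\nu$ satisfies the hypothesis of \cite{AST}:
\begin{equation}\label{H}\tag{H}
\sum_k k\nu(k)=1,\qquad \sigma^2:=\sum_k(k-1)^2\nu(k)>0,\qquad \sum_k e^{\lambda k}\nu(k)<\infty\ \text{ for some }\lambda>0 .
\end{equation}
For a finite $A\subset\Z^2$, let $\partial A$ be the set of sites outside $A$ with a neighbour in $A$. Let $\partial_\infty A$ be the part of $\partial A$ in the infinite component of $\Z^2\setminus A$. The radius of $A(t)$ is of order $\sqrt t$, so a smooth boundary would have about $t^{1/2}$ sites.

\begin{Theorem}\label{th:main}
There is $\delta=\delta(\nu)>0$ such that almost surely, for all large $t$,
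\[ t^{\frac12+\delta}\le|\partial_\infty A(t)|\le|\partial A(t)|\le t^{1-\delta}. \]
\end{Theorem}

The roughness is not confined to the lattice scale.

\begin{Theorem}\label{th:limit}
The sets $t^{-1/2}\partial A(t)$ are tight for the Hausdorff distance. There is $\delta=\delta(\nu)>0$ such that every subsequential limit in law $\Gamma$ has the following properties.
\begin{itemize}
\item[(i)] Almost surely, $\Gamma$ has upper box dimension at most $2-\delta$.
\item[(ii)] Almost surely, $\Gamma$ contains a compact connected set separating $0$ from infinity, and every compact connected subset of $\Gamma$ with more than one point has Hausdorff dimension at least $1+\delta$.
\item[(iii)] $\P(\Gamma=F)=0$ for every fixed compact set $F$.
\end{itemize}
\end{Theorem}

Thus $\Gamma$ contains no rectifiable arc. By (iii) it is never deterministic, which answers the question above. To follow the dependence on $\nu$, define the perimeter exponents
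\[ \underline D(\nu):=\liminf_{t\to\infty}\frac{\log\E|\partial A(t)|}{\log\sqrt t},\qquad
\overline D(\nu):=\limsup_{t\to\infty}\frac{\log\E|\partial A(t)|}{\log\sqrt t}. \]

\begin{Theorem}\label{th:exp}
We have $1<\underline D(\nu)\le\overline D(\nu)<2$. Moreover, for every $\e>0$ there are $\sigma_0,\sigma_1\in(0,\infty)$, depending only on $\e$, such that the following hold.
\begin{itemize}
\item[(i)] If $\sigma\le\sigma_0$, then $\overline D(\nu)\le1+\e$, and almost surely $|\partial A(t)|\le t^{\frac12+\e}$ for all large $t$.
\item[(ii)] If $\sigma\ge\sigma_1$, then
\[ 4-2\sqrt2-\e\le\underline D(\nu)\le\overline D(\nu)\le4-2\sqrt2+\frac{6\pi}{\sigma^2}. \]
\end{itemize}
\end{Theorem}

The exponents exceed $1$ but come arbitrarily close to it, so they take infinitely many values as $\nu$ varies. By Theorem \ref{th:main} and part (i), no single exponent can describe the almost sure growth of the perimeter for all $\nu$ either.

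The dimension bounds rest on an estimate which holds for every initial configuration $\eta$. We write $\sS(\eta)$ for the cluster that $\eta$ produces.

\begin{Theorem}\label{th:dec}
There are $M,r_0\in[2,\infty)$ and $\rho<1$, depending only on $\nu$, with the following property. If $x_1,\dots,x_k\in\R^2$ and $r_1,\dots,r_k\ge r_0$, and the discs $B(x_i,Mr_i)$ are disjoint and contain no particle of $\eta$, then
\begin{equation}\label{eq:dec}
\P\big(\partial\sS(\eta)\cap B(x_i,r_i)\ne\emptyset\ \text{ for all }i\le k\big)\le\rho^k .
\end{equation}
\end{Theorem}

\subsection{Sketch of the proof}
\subsubsection{Decoupling and fractality}
A BRW reaches distance $r$ with probability of order $r^{-2}$, and it then carries order $r^2$ particles. In the plane this is comparable to the area of a disc of radius $r$. So the first avalanche to touch such a disc has a positive chance of covering it entirely, after which the boundary can never meet it.

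Different discs exchange particles, and these events are far from independent. We therefore prove the one-disc statement against an adversary who decides when and where particles arrive, and when the process stops. The adversary's values for disjoint discs multiply to a supermartingale, which gives Theorem \ref{th:dec}.

By \eqref{eq:dec}, the boundary is very unlikely to follow a line segment. A set which fails to do so at half of all scales is porous, and the paths it contains are long. This gives Theorems \ref{th:main} and \ref{th:limit}.

\subsubsection{Small and large variance}
For small $\sigma$, the odometer in most squares around a boundary site is close to a solution of the obstacle problem, whose free boundary has finite length. The work lies in showing that the other squares are rare along every chain of scales. For large $\sigma$, the settled particles are a small fraction of the population at each scale. The exponent is then governed by the equation $\nabla^2V=2\sigma^2V^2$ of the free branching process.

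\subsection{Related models and open questions}
For external DLA, Dembo and Junge \cite{DJ} recently proved that the number of boundary edges is linear in the number of particles; fractality of its scaling limit remains a conjecture. The number $4-2\sqrt2$ is the dimension of the boundary of the range of planar super-Brownian motion, found by Mytnik and Perkins \cite{MP} and by Hong, Mytnik and Perkins \cite{HMP}. Avoidance probabilities for that process and for free BRWs are studied in \cite{AW,LG}. These works concern particles which do not interact.

Several of our tools are borrowed. Ghost particles come from \cite{LBG}, and martingales built from test functions are central in \cite{JLS}. Inequality \eqref{eq:dec} is a strong form of hypothesis (H2) of Aizenman and Burchard \cite{AB}, and the subdivision of paths in Section \ref{sec:dim} is their argument. The Brownian frontier was treated in a similar spirit in \cite{BJPP}. The upper bound on the dimension is a mean porosity argument, as in \cite{KR}. The link between IDLA and the obstacle problem is due to Levine and Peres \cite{LP}. Contracting the number of particles across shells, as in Lemma \ref{le:pen}, follows the plan of \cite{DLYY,AST}.

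\subsubsection{Open questions}
We do not prove that $\underline D=\overline D$, nor that the limit in Theorem \ref{th:limit} is unique. The lower bound in Theorem \ref{th:exp}(ii) is proved for the mean perimeter only. We expect a single exponent $D(\sigma^2)$, continuous and increasing. A non-rigorous linearisation around a flat front suggests $D=1+\sigma^2/(4\pi)+o(\sigma^2)$.

\subsection*{Organization of the paper}
Section \ref{sec:def} defines the model and Section \ref{sec:pre} collects preliminary estimates. Theorem \ref{th:dec} is proved in Section \ref{sec:dec}, and Theorems \ref{th:main} and \ref{th:limit} in Section \ref{sec:dim}. Sections \ref{sec:small} and \ref{sec:large} treat small and large variance.

\subsection*{Notation}
$B(x,r)$ is the open Euclidean disc, or its set of sites. Squares are half-open and parallel to the axes. A square $Q$ has centre $c_Q$, and $aQ$ is its concentric dilate by $a$. A lattice square of side $R$ contains $R^2$ sites. We write $\av v(x)$ for the mean of $v$ over the four neighbours of $x$, and set $\Delta=\av-I$ and $\langle u,v\rangle=\sum_xu(x)v(x)$. The continuum Laplacian is $\nabla^2$. Constants $c,C$ may change from line to line, and may depend on $\nu$ unless they are called absolute. Standard random walk estimates can be found in \cite{LL}.

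\section{Definition of BIDLA}\label{sec:def}
A configuration is a finitely supported map $\eta:\Z^2\to\N$. A site $x$ is \emph{occupied} if $\eta(x)\ge1$ and \emph{unstable} if $\eta(x)\ge2$. \emph{Toppling} an unstable site removes one of its particles and creates a $\nu$-distributed number of children, each at an independent uniform neighbour. Occupied sites stay occupied. The \emph{odometer} $u(x)$ counts the topplings at $x$.

We use the Abelian property \cite[Appendix A]{AST}. Draw in advance the outcomes of the successive topplings at each site, and topple unstable sites of a set $D$ until none is left. Almost surely this ends, and the final configuration and odometer do not depend on the order. For $D=\Z^2$, the final occupied set is $\sS(\eta)$. The BIDLA process is the increasing sequence of connected sets $A(t)=\sS(t\1_0)$. The number of particles is a nonnegative martingale under topplings, so $\E|A(t)|\le t$.

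\paragraph{Evolutions.}
An \emph{evolution} is a sequence of operations, each chosen as a function of the past, which either topple an unstable site or add a particle. We write $\eta$ and $u$ for the current configuration and odometer, and $\alpha(x)$ for the number of particles present at $x$ initially or added there so far. Then
\begin{equation}\label{eq:noise}
\eta=\alpha+\Delta u+\zeta ,
\end{equation}
where the \emph{noise} $\zeta$ is the sum of the centred increments of the topplings. It is a martingale, and a toppling at $x$ changes $\langle\zeta,\phi\rangle$ by an amount of variance
\begin{equation}\label{eq:var}
\sigma^2(\av\phi(x))^2+\big[\av(\phi^2)(x)-(\av\phi(x))^2\big].
\end{equation}

\paragraph{Ghosts.}
Regard the first particle at each site as settled, and only ever topple the others. If each settled particle launches an independent BRW, its \emph{ghost}, then particles and ghosts together form independent BRWs started from $\alpha$. In particular, the descendants of any particle are dominated by a free BRW.

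\paragraph{Freezing.}
A configuration is \emph{of type $(z,r,N)$} if it has no unstable site outside $B(z,r)$, no particle in $B(z,r-1)$, and $N$ particles in $B(z,r)$. To \emph{freeze at} an empty disc $B(z,r)$ is to stabilize its complement. The result is of type $(z,r,N)$ for a random $N$.

\section{Preliminaries}\label{sec:pre}
\subsection{Two families of supermartingales}
Set $\vartheta=(1+\sigma^2)/2$.

\begin{Lemma}\label{le:exp}
Let $v\ge0$ be finitely supported and let $\lambda>0$. For any evolution, with probability at least $1-e^{-\lambda}$ we have at all times
\[ \langle\alpha,v\rangle+\big\langle u,\Delta v-\vartheta\,\av(v^2)\big\rangle\le\langle\eta,v\rangle+\lambda . \]
\end{Lemma}
\begin{proof}
Let $S\ge0$ be the sum of $v$ over the children created by a toppling at $x$. Then $\E S=\av v(x)$, and $\E S^2\le2\vartheta\,\av(v^2)(x)$ by \eqref{eq:var}. Since $e^{-s}\le1-s+s^2/2$ for $s\ge0$,
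\[ \log\E e^{v(x)-S}\le-\Delta v(x)+\vartheta\,\av(v^2)(x). \]
Hence $\exp(\langle\alpha-\eta,v\rangle+\langle u,\Delta v-\vartheta\av(v^2)\rangle)$ is a supermartingale started from $1$. The maximal inequality concludes.
\end{proof}

Let $f$ be the generating function of $\nu$, and set $\psi(s)=f(1-s)-1+s$, so that $\psi(s)\sim\sigma^2s^2/2$ as $s\to0$. For $g:\Z^2\to[0,1]$ put
\begin{equation}\label{eq:Pi}
\Pi_g=\prod_x(1-g(x))^{\eta(x)} .
\end{equation}
A toppling at $x$ replaces a factor $1-g(x)$ by a factor of mean $f(1-\av g(x))$. So $\Pi_g$ is a supermartingale under topplings at sites where $\Delta g\ge\psi(\av g)$, and a submartingale where $\Delta g\le\psi(\av g)$.

\subsection{On Branching Random Walks}
By \cite[Lemma 3.8]{AS}, in the form given in \cite[Proposition 3.1]{AST},
\begin{equation}\label{eq:reach}
\P\big(\text{a BRW started at $x$ leaves }B(x,r)\big)\le Cr^{-2}.
\end{equation}

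\begin{Lemma}\label{le:big}
For every $K$ there is $c_K>0$ such that the following holds for large $s$. Add a particle at the centre $y$ of a fully occupied disc $B(y,s)$. There is an evolution, toppling only in this disc, which with probability at least $c_Ks^{-2}$ produces $Ks^2$ or more particles in it.
\end{Lemma}
\begin{proof}
Within the disc the new particle evolves as a free BRW. Stop its descendants when they leave $B(y,s/3)$, and let $Z$ be the number of stopped particles. Then $\E Z=1$, and $\operatorname{Var}Z$ is $\sigma^2$ times the mean exit time of a simple random walk, so $\E Z^2\le Cs^2$. We have
\[ 1\le as^2\,\P(Z>0)+\big(\E Z^2\cdot\P(Z>as^2)\big)^{1/2}. \]
By \eqref{eq:reach}, this gives $\P(Z>as^2)\ge cs^{-2}$ for a small fixed $a>0$.

On this event, repeat the experiment independently from $\lceil as^2\rceil$ of the stopped particles. The number of successes is binomial, with mean bounded below and a number of trials tending to infinity. It therefore exceeds $K/a$ with probability bounded below. All these particles lie in $B(y,2s/3+2)$.
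\end{proof}

\subsection{A covering lemma}
We need to cover a square without leaving a single hole, even when particles are added adaptively.

\begin{Lemma}\label{le:cover}
There is an absolute integer $L_0\ge2$ with the following property. Let $Q$ be a lattice square whose side $R>1$ is a power of $L_0$, and let $K\ge1$. For any evolution, with probability at least $1-Ce^{-cK}$, the square $Q$ is fully occupied at every time at which $3Q$ is stable and $\alpha(Q)\ge KR^2$.
\end{Lemma}
\begin{proof}
Write $L=L_0$. Let $Q'$ be one of the $L^2$ subsquares of side $R/L$, and let $\pi$ be the uniform probability on $Q'$. For a simple random walk $(S_k)$ with exit time $\tau$ from $3Q$, set
\[ h(x)=\E_x\sum_{k<\tau}(1+R^{-2})^{-k-1}\pi(S_k). \]
Then $h\le L^2$ and $\sum_xh(x)\le R^2$, while $\Delta h=R^{-2}h-\pi$ on $3Q$. Also $h\ge c_0$ on $Q$, with $c_0>0$ absolute and independent of $L$. Indeed, the killed walk goes from any site of $Q$ to any other in $k$ or $k+1$ steps with probability at least $cR^{-2}$, for $4R^2\le k\le8R^2$.

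Take $v=\theta h/R^2$ with $\theta=1/(4\vartheta L^2)$. On $3Q$ we have $\av v\le2v$, hence $\vartheta\av(v^2)\le v/(2R^2)$. Off $3Q$ we have $\Delta v=\av v\ge\vartheta\av(v^2)$. So, everywhere,
\[ \Delta v-\vartheta\av(v^2)\ge\frac{\theta}{R^2}\Big(\frac h{2R^2}-\pi\Big). \]
Let $\bar u(Q)$ be the mean of $u$ over $Q$, and put $m(Q)=(\alpha(Q)+\bar u(Q))/R^2$. When $3Q$ is stable, $\langle\eta,v\rangle\le\theta$. By Lemma \ref{le:exp}, with probability at least $1-e^{-\lambda}$ we have at all such times
\begin{equation}\label{eq:harnack}
\frac{\bar u(Q')}{R^2}\ge\frac{c_0}2\,m(Q)-1-\frac\lambda\theta .
\end{equation}

Fix $L$ with $L^2\ge16/c_0$. We may assume $K\ge4/c_0$. Subdivide $Q$ repeatedly down to single sites, and apply \eqref{eq:harnack} to every square of generation $j$ and each of its children, with $\lambda_j=\theta c_02^jK/8$. The total probability of failure is at most $\sum_jL^{2j+2}e^{-\lambda_j}\le Ce^{-cK}$.

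If there is no failure, then $m\ge2^jK$ for a square of generation $j$ implies $\bar u/(\text{side})^2\ge2^{j+1}K$ for each of its children. The triples of these squares are all contained in $3Q$. By induction $u>0$ at every site of $Q$, and sites which have toppled are occupied.
\end{proof}

By \eqref{eq:reach} and Lemma \ref{le:cover}, for $R\ge1$,
\begin{equation}\label{eq:size}
\P\big(A(t)\not\subseteq B(0,R)\big)\le Ct/R^2,\qquad \P\big(B(0,R)\not\subseteq A(t)\big)\le Ce^{-ct/R^2}.
\end{equation}
Monotonicity in $t$ and the Borel--Cantelli Lemma along $t=2^n$ then give, almost surely for large $t$,
\begin{equation}\label{eq:sizeas}
B(0,\sqrt t/\log t)\subseteq A(t)\subseteq B(0,\sqrt t\log t).
\end{equation}

\section{Decoupling of the boundary}\label{sec:dec}
\subsection{A game in one disc}
Given $x$ and a large $r$, define the \emph{target} $T=B(x,2r)$, the \emph{gate} $G=B(x,4r)$ and the \emph{arena} $D=B(x,Mr)$. The absolute constant $M$ is chosen so that some lattice square $Q^*\supseteq B(x,5r)$, with side a power of $L_0$, satisfies $3Q^*\subseteq D$. The \emph{ring} is the set of sites of $G$ with a neighbour outside $G$.

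The state of the game is a set $S\subseteq D$ of occupied sites. It is \emph{mixed} if $T$ meets both $S$ and its complement. At each turn an adversary, who sees the past, makes one of three moves.
\begin{itemize}
\item \emph{Feed}: add a particle on the ring, stabilize $D$, and discard the particles which leave $D$.
\item \emph{Plant}: add a particle at an empty site of $D\setminus G$.
\item \emph{Pass}: do nothing.
\end{itemize}

\begin{Proposition}\label{prop:game}
There are $r_0<\infty$ and $\rho<1$ such that for $r\ge r_0$, every strategy and every $n$, the game started from $S=\emptyset$ is mixed after $n$ moves with probability at most $\rho$.
\end{Proposition}
\begin{proof}
Let $\tau$ be the first move after which $S$ meets $T$. It is a feed. By \eqref{eq:reach}, given the past, any feed sends a particle to $T$ with probability at most $C_1r^{-2}$.

Let $\e>0$ be small, and let $R$ be the power of $L_0$ with $\e r/L_0<R\le\e r$. Choose at most $Cr/R$ lattice squares of side $R$, and assign to each site $y$ of the ring one of them which contains $B(y,R/4)$. Call a feed at $y$ \emph{good} if $B(y,R/4)$ is fully occupied just before it, and \emph{bad} otherwise. Let $p_g$ and $p_b$ be the probabilities that $\tau\le n$ and that move $\tau$ is a good feed, respectively a bad one.

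\emph{Bad feeds are few.} The game is an evolution, and $D$ is stable between moves. Apply Lemma \ref{le:cover} to each of the chosen squares with $K=\e^{-1/2}$. Outside an event of probability $C\e^{-1}\exp(-c\e^{-1/2})$, each square is fully occupied as soon as it has received $KR^2$ feeds. The total number of bad feeds is then at most $CKRr\le C\e^{1/2}r^2$. A union bound over the first $C\e^{1/2}r^2$ bad feeds gives
\[ p_b\le C\e^{-1}\exp(-c\e^{-1/2})+C\e^{1/2}. \]
Fix $\e$ so that $p_b\le1/2$.

\emph{Good feeds may cover the target.} Let $R^*\le Cr$ be the side of $Q^*$, and let $K^*$ be such that the failure probability in Lemma \ref{le:cover} is at most $1/2$. We may order the topplings of a feed as we wish. By Lemma \ref{le:big}, with probability at least $cr^{-2}$ a good feed at $y$ produces $K^*(R^*)^2$ particles in $B(y,R/4)\subseteq Q^*$. Lemma \ref{le:cover}, applied to the rest of the stabilization, then covers $Q^*$ with probability at least $1/2$. So, given the past, a good feed covers $T$ with probability at least $c_1r^{-2}$, where we may take $c_1<C_1$.

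Let $E=\sum_{k\le n}\P(\tau\ge k,\text{ move $k$ is a good feed})$. Then $p_g\le C_1r^{-2}E$. The probability that $\tau\le n$ and that move $\tau$ is a good feed which covers $T$ is at least $c_1r^{-2}E\ge(c_1/C_1)p_g$. A covered target is never mixed again. Since $p_b+p_g\le1$ and $p_b\le1/2$, the probability of being mixed after $n$ moves is at most
\[ p_b+\Big(1-\frac{c_1}{C_1}\Big)p_g\le1-\frac{c_1}{2C_1}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{th:dec}}
The game has finitely many states and moves. Let $\Psi_0$ be the indicator of the mixed states, and let $\Psi_{n+1}(S)$ be the maximum over moves of $\E\Psi_n(S')$, where $S'$ is the state after the move. Since passing is allowed, $\Psi_n$ increases to a limit $\Psi$. We have $\Psi\ge\Psi_0$, and $\Psi(S)\ge\E\Psi(S')$ for every move. Proposition \ref{prop:game} gives $\Psi(\emptyset)\le\rho$. Let $T_i,G_i,D_i,\Psi^{(i)}$ be these objects for $(x_i,r_i)$.

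We stabilize $\eta$ in a particular order. Maintain a set $S$ of settled particles, initially empty, and a list of waiting particles, initially all those of $\eta$. At each step remove the first particle from the list, say at the site $y$.
\begin{itemize}
\item If $y$ is in no gate and $y\notin S$, add $y$ to $S$.
\item If $y$ is in no gate and $y\in S$, topple the particle and put its children on the list.
\item If $y\in G_i$, stabilize $\1_S+\1_y$ in $D_i$, leaving the waiting particles where they are. Update $S\cap D_i$, and put the particles which leave $D_i$ on the list.
\end{itemize}
Only unstable sites are toppled, so the procedure ends with $S=\sS(\eta)$. A waiting particle in $G_i$ was born from a toppling outside $G_i$, so it lies on the ring. Hence each step changes at most one of the sets $S\cap D_i$, and does so by a move of the $i$-th game.

It follows that $\prod_i\Psi^{(i)}(S\cap D_i)$ is a bounded supermartingale, started from at most $\rho^k$. If $\partial\sS(\eta)$ meets every $B(x_i,r_i)$, then all the final states are mixed and the product equals $1$. This proves \eqref{eq:dec}. \qed

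\section{The dimension bounds}\label{sec:dim}
\subsection{Flat squares are rare}
Fix a large integer $m$ and a square $Q_0$ of side $\ell_0$. Repeated subdivision into $m^2$ children gives squares of level $j$ and side $\ell_j=\ell_0m^{-j}$. Let $\Gamma\subset\R^2$ be compact. A square $Q$ of side $\ell$ is \emph{flat} if $B(c_Q,3\ell)$ contains a segment of length $\ell$ all of whose points are within $4\ell/\sqrt m$ of $\Gamma$. We say that $\Gamma$ is \emph{rough at depth $J$} if, for every square of level $J$, at most $J/2$ of its $J$ ancestors are flat.

\begin{Lemma}\label{le:rough}
Suppose that a random $\Gamma$ satisfies \eqref{eq:dec}, in place of $\partial\sS(\eta)$, for all families of discs of radii at least $\ell_J$ whose $M$-fold dilates are disjoint and avoid the origin. If $m$ is large in terms of $M$ and $\rho$, then $\Gamma$ is rough at depth $J$ with probability at least $1-m^{-20J}$.
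\end{Lemma}
\begin{proof}
Fix a square of level $J$, with centre $z$, and a set $I$ of at least $J/2$ levels below $J$. Suppose that the ancestors at these levels are flat.

For $j\in I$, round the endpoints of the corresponding segment to a grid of mesh $\ell_j/m$. There are at most $Cm^4$ possible rounded segments. Each lies in $B(z,4\ell_j)$ and has length at least $\ell_j/2$. Along it place discs of radius $r_j=5\ell_j/\sqrt m$, with consecutive centres $2Mr_j$ apart. All of them meet $\Gamma$.

Discard the boundedly many discs whose $M$-fold dilates meet $B(z,5\ell_{j+1})$ or contain the origin. At least $c\sqrt m$ remain, and their dilates lie in $B(z,5\ell_j)\setminus B(z,5\ell_{j+1})$. So the dilates are disjoint across all $j\in I$. Summing \eqref{eq:dec} over all choices, the probability of not being rough is at most
\[ m^{2J}\,2^J\big(Cm^4\rho^{c\sqrt m}\big)^{J/2}\le m^{-20J}.\qedhere \]
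\end{proof}

From now on $m$ is fixed. Choose $\delta>0$ with
\[ m\sqrt{m^2-1}\le m^{2-\delta},\qquad \sqrt{(m-1)(m+2)}\ge m^{1+\delta}. \]

\begin{Lemma}\label{le:det}
\begin{itemize}
\item[(i)] If $\Gamma$ is rough at depth $J$, it meets at most $m^{(2-\delta)J}$ squares of level $J$.
\item[(ii)] Let $i\le J$. Let $\gamma\subset Q_0$ be a path whose endpoints are at least $\ell_i$ apart, and all of whose points are within $\ell_J$ of $\Gamma$. Then $\gamma$ carries a probability measure $\mu$ such that
\[ \sup_x\mu(B(x,\ell_j))\le C(m+2)^im^{-(1+\delta)j} \]
for every depth $j\in[i,J]$ at which $\Gamma$ is rough.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) If $Q$ is not flat, some point of its horizontal median is farther than $4\ell/\sqrt m$ from $\Gamma$, so some child of $Q$ misses $\Gamma$. Descend from $Q_0$ by choosing uniformly among the children which meet $\Gamma$. Each square of level $J$ meeting $\Gamma$ is reached with probability at least $(m^2(m^2-1))^{-J/2}$. This bounds their number.

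(ii) A \emph{piece of level $j$} is a subpath stopped when it first reaches distance $\ell_j$ from its starting point. Begin with the initial piece of level $i$ of $\gamma$. Given a piece of level $j<J$ from $x$ to $y$, write $\ell=\ell_j$ and $\ell'=\ell/m$, and define its children as follows. Set $x_1=x$. If the rest of the piece after $x_n$ stays in $B(x_n,\ell')$, stop. Otherwise let $\gamma_n$ be the piece of level $j+1$ starting at $x_n$, and let $x_{n+1}$ be the last point of the parent piece within distance $\ell'/m$ of $\gamma_n$.

Distinct children are at distance at least $\ell'/m$. If there are $k$ of them, the polygon $x_1,\dots,x_{k+1},y$ has $k$ edges of length at most $(1+1/m)\ell'$ and one shorter than $\ell'$. Its length is at least $\ell$, which forces $k\ge m-1$.

Suppose that $k\le m+1$. The polygon then has length at most $\ell+4\ell'$, so it lies in an ellipse with foci $x,y$ and semi-minor axis at most $2\ell/\sqrt m$. Every point of the segment $[x,y]$ is therefore within $3\ell/\sqrt m$ of a vertex, and within $4\ell/\sqrt m$ of $\Gamma$. Hence every square of level $j$ which meets the piece is flat.

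Give mass $1$ to the initial piece, split the mass of each piece equally among its children, and place the mass of each piece of level $J$ at its starting point. This defines $\mu$. Suppose that $\Gamma$ is rough at depth $j$, and consider the squares containing one point of a given piece of level $j$. By the previous paragraph, at least $j/2-i$ ancestors of the piece have $m+2$ or more children. Its mass is therefore at most
\[ (m-1)^{-(j-i)}\Big(\frac{m-1}{m+2}\Big)^{j/2-i}\le(m+2)^im^{-(1+\delta)j}. \]
Pieces of level $j$ are $\ell_j/m$ apart, so a disc of radius $\ell_j$ meets at most $Cm^2$ of them.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:limit}}
The next lemma will be used again in Section \ref{sec:small}.

\begin{Lemma}\label{le:annuli}
Let $1\le s<2$, and write $X_R$ for the number of sites of $\partial A(t)$ in $B(0,2R)\setminus B(0,R)$. Suppose that $\P(X_R>CR^s)\le CR^{-10}$ for all $t,R\ge1$. Then $\overline D\le s$, and almost surely $|\partial A(t)|\le t^{s/2+o(1)}$.
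\end{Lemma}
\begin{proof}
By \eqref{eq:size}, $\E X_R\le CR^s\min(1,t/R^2)+CR^{-8}$. Summing over dyadic $R$ gives $\E|\partial A(t)|\le Ct^{s/2}$. For the second claim, apply the Borel--Cantelli Lemma to the dyadic $R$ between $t^{1/4}$ and $2\sqrt t\log t$, and use \eqref{eq:sizeas}. Smaller $R$ contribute $O(t^{1/2})$ sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Given $R\ge1$, choose $Q_0\supseteq B(0,3R)$ with side $r_0m^J\le CR$. By Theorem \ref{th:dec} and Lemma \ref{le:rough}, the set $\Gamma=\partial A(t)$ is rough at depth $J$ with probability at least $1-CR^{-20}$. Lemmas \ref{le:det}(i) and \ref{le:annuli} give $\overline D\le2-\delta$ and the upper bound.

For the lower bound take $R=\sqrt t\log t$. Almost surely for large $t$, the set $\Gamma$ is rough at depth $J$ and \eqref{eq:sizeas} holds. The dual edges separating $A(t)$ from $\partial_\infty A(t)$ form a closed curve, the \emph{outer contour}. It surrounds $A(t)$ and stays within distance $1$ of $\partial_\infty A(t)$. By \eqref{eq:sizeas} it contains a path as in Lemma \ref{le:det}(ii), with $i=O(\log\log t)$.

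The discs of radius $\ell_J=r_0$ centred on $\partial_\infty A(t)$ cover this path, and each has $\mu$-mass at most $t^{-(1+\delta)/2+o(1)}$. So $|\partial_\infty A(t)|\ge t^{(1+\delta)/2-o(1)}$. The theorem follows after decreasing $\delta$. We have also proved $1<\underline D\le\overline D<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
Tightness follows from \eqref{eq:size}. Meeting finitely many open discs is an open condition, so $\Gamma$ satisfies \eqref{eq:dec} for discs of all radii whose dilates are disjoint and avoid $0$. By Lemma \ref{le:rough} and the Borel--Cantelli Lemma, almost surely for every integer $n$, the set $\Gamma$ is rough at all large depths in $Q_0=[-n,n)^2$. Take $n$ so large that $\Gamma$ lies in the interior of $Q_0$. Lemma \ref{le:det}(i) gives (i).

Let $F\subseteq\Gamma$ be compact and connected, with two points at distance at least $\ell_i$. For every large $J$ these points are joined by a path in the $\ell_J$-neighbourhood of $F$. Let $\mu$ be a weak limit of the measures given by Lemma \ref{le:det}(ii). It is supported on $F$, and $\mu(B(x,r))\le C'r^{1+\delta}$ for all $x$ and all small $r$. By the mass distribution principle, $F$ has Hausdorff dimension at least $1+\delta$.

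Along a further subsequence, the rescaled outer contours converge jointly with the boundaries. Their limit is a compact connected subset of $\Gamma$. It avoids $0$ by \eqref{eq:size}, and it separates $0$ from infinity because the contours do. This proves (ii).

In particular $\Gamma$ is infinite. If $F$ is a fixed infinite set, small discs around $k$ of its nonzero points give $\P(F\subseteq\Gamma)\le\rho^k$ for every $k$. This proves (iii).
\end{proof}

\section{The perimeter for small variance}\label{sec:small}
In this section $\sigma\le1$, and constants are absolute unless stated otherwise.

\subsection{How far a few particles can travel}
The constant in \eqref{eq:reach} blows up as $\sigma\to0$. The following substitute exploits settling.

\begin{Lemma}\label{le:pen}
Starting from a configuration of type $(z,r,N)$, the probability that a particle ever enters $B(z,r/2)$ is at most $C\sqrt N/r$.
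\end{Lemma}
\begin{proof}
Consider a configuration of type $(z,s,N)$ with $N\ge1$ and $h:=4\sqrt N\le s/2$. Freezing at $B(z,s-h)$ gives one of type $(z,s-h,N')$. We claim that
\begin{equation}\label{eq:contract}
\E N'\le(1-c)N .
\end{equation}

First stabilize the annulus $D=B(z,s+h)\setminus B(z,s-h)$, with odometer $u$. Let $\mu$ denote the $N$ particles initially in $B(z,s)$. Let $F$ be the set of sites of $D$ at which these particles or their descendants settle, and put $n=\E|F|$. Since $\E N'\le N-n$, it suffices to show that $n\ge cN$.

Let $G$, $p_k$ and $\tau$ be the Green's function, transition kernel and exit time of simple random walk killed outside $D$. Then $\E_x\tau\le Ch^2$, and
\[ \sum_yG(x,y)^2=\sum_k(k+1)p_k(x,x)\le C\sum_k\P_x(\tau>\lfloor k/2\rfloor)\le Ch^2 . \]
By \eqref{eq:noise}, $u=G(\mu-\1_F+\zeta)$ on $D$. Domination by free BRWs gives $\E\sum_xu(x)\le CNh^2$, so the noise is bounded in $L^2$ and has mean zero. By \eqref{eq:var}, $\E\|G\zeta\|_2^2\le Ch^2\cdot Nh^2$. Also $\|G\mu\|_2\le CNh$. Since $0\le u\le G\mu+|G\zeta|$, we get $\E\|u\|_2^2\le CNh^4$.

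Let $U$ be the sum of $u$ over $D\cap B(z,s)$. A walk started from a site of $\mu$ spends mean time at least $ch^2$ in this set before $\tau$. Hence
\[ \E U\ge ch^2N-Ch^2n . \]
On the other hand, the sites of $B(z,s)$ which topple belong to $F$, so the Cauchy--Schwarz inequality gives
\[ (\E U)^2\le n\,\E\|u\|_2^2\le CnNh^4 . \]
Together these bounds force $n\ge cN$, proving \eqref{eq:contract}.

Now iterate from $s_0=r$, with $s_{k+1}=s_k-4\sqrt{N_k}$, as long as $N_k\ge1$ and $s_{k+1}\ge r/2$. By \eqref{eq:contract}, $\E\sum_k\sqrt{N_k}\le C\sqrt N$. If a particle enters $B(z,r/2)$, then $4\sum_k\sqrt{N_k}>r/2$. Markov's inequality concludes.
\end{proof}

\subsection{Exceptional squares}
Let $\Lambda$ be a lattice square whose side $r\ge2$ is a power of two. Consider an initial configuration with no particle in $10\Lambda$. Let $A$ and $u$ be the final cluster and odometer. For a dyadic subsquare $Q$ of $\Lambda$ with side $\ell$, set
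\[ \hat Q=B(c_Q,4\ell),\qquad Y(Q)=\ell^{-4}\sum_{x\in\hat Q}u(x)+\ell^{-2}|A\cap\hat Q| . \]
We show that around a boundary site, $Y$ is rarely large and rarely small.

\begin{Lemma}\label{le:thick}
For each site $z\in\Lambda$, with probability at least $1-r^{-20}$, either $z\in A$ or $\sum_{Q\ni z}Y(Q)\le C\log r$.
\end{Lemma}
\begin{proof}
Translate $z$ to $0$. Let $h(x)=|x|^{-2}$ for $x\ne0$, and $h(0)=4$. If $|x|=1$ then $\Delta h(x)=5/16$. If $q=|x|^2\ge2$ then, by convexity,
\[ \av h(x)=\frac12\sum_{i=1}^2\frac{q+1}{(q+1)^2-4x_i^2}\ge\frac{q+1}{q^2+1}. \]
So $\Delta h\ge c|x|^{-4}$ off the origin. For a small absolute $\theta>0$, the function $v=\theta(h-(5r)^{-2})_+$ therefore satisfies
\[ \Delta v-\vartheta\av(v^2)\ge c|x|^{-4}\1_{|x|<5r}\qquad(x\ne0). \]
If $0\notin A$ then $u(0)=0$. Lemma \ref{le:exp} with $\lambda=20\log r$ then gives $\sum_{0<|x|<5r}u(x)|x|^{-4}\le C\log r$. To conclude, note that $\sum_{Q\ni0}\ell^{-4}\1_{x\in\hat Q}\le C|x|^{-4}\1_{|x|<5r}$, and that the second term of $Y$ is bounded.
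\end{proof}

\begin{Lemma}\label{le:thin}
For every $\beta\in(0,1)$ there is $\kappa=\kappa(\beta)>0$ such that, for any site $z$ and any $k$ distinct dyadic squares containing $z$, of sides at least $4$,
\[ \P\big(z\in\partial A,\ \text{and }Y(Q)<\kappa\text{ for all these squares }Q\big)\le\beta^k . \]
\end{Lemma}
\begin{proof}
Freeze successively at $B(z,r)$, $B(z,r/2)$, and so on. Let $Q\ni z$ have side $\ell$, and consider the stage which starts from a configuration of type $(z,\ell,N)$ and freezes at $B(z,\ell/2)$. If $z\in\partial A$, a particle enters $B(z,\ell/2)$ during this stage. The quantity $Y(Q)$, computed from the current odometer and occupied set, only increases with time. So it suffices to show that, given the past, with probability at least $1-\beta$ either no particle enters or the stage ends with $Y(Q)\ge\kappa$.

If $N\le a\ell^2$ with $a=a(\beta)$ small, this is Lemma \ref{le:pen}. Otherwise, fix a smooth $\phi:\R^2\to[0,1]$ equal to $1$ on $\{3/4\le|x|\le1\}$ and supported in $\{1/2<|x|<2\}$. Set $\lambda=\log(1/\beta)$ and $b=(1+\lambda)/a$. Apply Lemma \ref{le:exp} to the stage, with $v(x)=b\ell^{-2}\phi((x-z)/\ell)$. At the end of the stage the support of $v$ is stable. So with probability at least $1-\beta$,
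\[ 1+\lambda\le\langle\alpha,v\rangle\le\lambda+C(b+b^2)Y(Q).\qedhere \]
\end{proof}

We next control the noise. Let $K$ be an integer and let $L\ge32$ be a power of two. The \emph{cells} of a square $Q$ of side $\ell$ are the squares $W$ of the dyadic grid with side $s=\ell/L$ and $3W\subseteq\hat Q$. Let $\zeta_W$ be the part of the noise produced by topplings in $3W$. Let $\mathfrak a$ be the potential kernel, so that $\Delta\mathfrak a=\1_0$, and set
\[ n_W(y)=\sum_x\Big(\mathfrak a(y-x)-\frac2\pi\log s\Big)\zeta_W(x),\qquad y\in3W . \]
By \eqref{eq:noise}, at the final time,
\begin{equation}\label{eq:cell}
\Delta(u+n_W)=\1_A\quad\text{at all sites whose neighbours lie in }3W .
\end{equation}
Let $U_W$ be the number of topplings in $3W$. Call $W$ \emph{noisy} if at the final time $U_W\le K\ell^4$ and $\|n_W\|_2^2>\sigma\ell^6$.

\begin{Lemma}\label{le:noisy}
Consider $k$ cells, belonging to squares whose sides satisfy $\log\ell\le\sigma^2\ell^2$. If their triples are disjoint, the probability that all of them are noisy is at most $(CK\sigma)^k$.
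\end{Lemma}
\begin{proof}
We have $\sum_{|y|\le5s}(\mathfrak a(y)-\frac2\pi\log s)^2\le Cs^2$, and the discrete gradient of $\mathfrak a$ at $y$ is at most $C/(1+|y|)$. By \eqref{eq:var}, a toppling in $3W$ increases $\|n_W\|_2^2$ on average by at most $C(\sigma^2s^2+\log s)\le C_2\sigma^2\ell^2$. Hence
\[ (\sigma\ell^6)^{-1}\Big(\|n_W\|_2^2+C_2\sigma^2\ell^2(K\ell^4-U_W)\Big), \]
stopped when $U_W$ reaches $K\ell^4$, is a nonnegative supermartingale. It starts from $C_2K\sigma$, and ends above $1$ if $W$ is noisy. Each toppling affects at most one of these $k$ processes, so their product is also a supermartingale.
\end{proof}

\subsection{Comparison with the obstacle problem}
We use three classical facts; see \cite{Caf} and \cite[Chapters 2 and 3]{PSU}. Suppose that $w\ge0$ solves $\nabla^2w=4\cdot\1_{w>0}$ in $B(0,2)$, with $\int w\le K$. Then:
\begin{itemize}
\item[(a)] the second derivatives of $w$ are bounded by $C_K$ in $B(0,3/2)$;
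\item[(b)] if $x\in B(0,1)$, $w(x)>0$ and $h<1$, then $\sup_{B(x,h)}w\ge h^2$;
\item[(c)] the set $\{x\in B(0,1):w>0,\ |\nabla w|\le h\}$ has area at most $C_Kh$.
\end{itemize}
In what follows, the \emph{children} of $Q$ are its $L^2$ subsquares of side $\ell/L$.

\begin{Lemma}\label{le:obst}
For every $K$ there is $C_K'$ with the following property. Given $L$ and $\kappa>0$, let $\sigma$ be small enough and $\ell$ large enough in terms of $K,L,\kappa$. If $Q$ has side $\ell$, no noisy cell, and $Y(Q)\le K$, then at most $C_K'L$ of its children $Q'$ satisfy $\kappa\le Y(Q')\le K$.
\end{Lemma}
\begin{proof}
The statement is deterministic. Suppose that it fails along a sequence with $\sigma\to0$ and $\ell\to\infty$. We may assume that the set of children in question is the same along the sequence. Centre $Q$ at the origin, divide lengths by $\ell$, and divide $u$ and $n_W$ by $\ell^2$.

Since $Y(Q)\le K$ and no cell is noisy, $n_W\to0$ in $L^2(3W)$ for every cell. The function $u+n_W$ is bounded in $L^1(3W)$, and by \eqref{eq:cell} its discrete Laplacian is bounded. By interior estimates it is precompact for uniform convergence on $2W$. The cells cover $B(0,3)$. So, along a subsequence, $u\to w$ in $L^2(B(0,2))$ and $\1_A\to\chi$ weakly, where
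\[ \nabla^2w=4\chi,\qquad 0\le\chi\le1,\qquad w\ge0,\qquad \int w\le K . \]
Since $u(1-\1_A)=0$, we have $\chi=1$ almost everywhere on $\{w>0\}$. Since $w\in W^{2,2}_{\rm loc}$, we have $\chi=0$ almost everywhere on $\{w=0\}$. Thus $w$ solves the obstacle problem above.

Let $x$ be the centre of one of the children in question. In the limit,
\[ \kappa\le L^4\int_{B(x,4/L)}w+L^2\int_{B(x,4/L)}\chi\le K . \]
So $B(x,4/L)$ contains a point where $w>0$ and a point where $w\le KL^{-2}$. At the second point, $w\ge0$ and (a) give $|\nabla w|\le C_K/L$. By (a), such a bound then holds throughout $B(x,6/L)\subset B(0,1)$. By (b), $w\ge L^{-2}$ at a point within $5/L$ of $x$. Hence $w>0$ on a disc of radius $c_K/L$ inside $B(x,6/L)$.

The discs $B(x,6/L)$ have bounded overlap. By (c) with $h=C_K/L$, the number of children in question is at most $L$ times a constant depending only on $K$. For $C_K'$ large this is a contradiction.
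\end{proof}

\subsection{Proof of Theorem \ref{th:exp}(i)}
Fix $\e>0$. We choose, in this order, $K$ large, $L=2^k$ with $2C_K'\le L^\e$, then $\kappa$ small, and finally $\sigma_0$ small. Let $\sigma\le\sigma_0$, and let $\ell_*\ge 4$ be such that Lemmas \ref{le:noisy} and \ref{le:obst} apply to sides at least $\ell_*$. Let $r$ be large, and let $J$ be the largest integer with $L^{-J-1}r\ge\ell_*$. Then $\log r\le2kJ$.

For a site $z\in\Lambda$ and an \emph{offset} $i\in\{0,\dots,k-1\}$, let $Q_j$ be the dyadic square of side $2^{-i}L^{-j}r$ containing $z$, for $0\le j\le J$. Call the step from $Q_j$ to $Q_{j+1}$ \emph{regular} if
\[ Y(Q_j)\le K,\qquad \kappa\le Y(Q_{j+1})\le K, \]
and $3W$ meets $\hat Q_{j+1}$ for every noisy cell $W$ of $Q_j$. At most $C_K'L$ children of a given square form a regular step. If the square has no noisy cell this is Lemma \ref{le:obst}. If it has one, only a bounded number of children are close enough to that cell.

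We bound the number of irregular steps on the event $z\in\partial A$.
\begin{itemize}
\item By Lemma \ref{le:thick}, outside an event of probability $r^{-20}$, some offset satisfies $\sum_jY(Q_j)\le C(\log r)/k\le2CJ$. For $K\ge2C/\e$, at most $\e J$ levels then have $Y>K$. They spoil at most $2\e J$ steps.
\item By Lemma \ref{le:thin}, for each offset, the probability that $z\in\partial A$ and $\e J$ or more of the levels $1,\dots,J$ have $Y<\kappa$ is at most $2^J\beta^{\e J}$. This is at most $L^{-20J}$ for a suitable $\beta=\beta(\e,L)$, which determines $\kappa$.
\item If step $j$ violates the condition on cells, there is a noisy cell with $3W\subseteq\hat Q_j\setminus\hat Q_{j+1}$. These regions are disjoint for different $j$. By Lemma \ref{le:noisy}, this happens at $\e J$ or more steps with probability at most $2^J(CL^2K\sigma)^{\e J}$. This is at most $L^{-20J}$ if $\sigma_0$ is small.
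\end{itemize}

From here on constants may depend on $\e$ and $\nu$. By a union bound over $z$, with probability at least $1-Cr^{-18}$, every site of $\partial A\cap\Lambda$ has an offset with at most $4\e J$ irregular steps. For each offset, the number of squares of level $J$ reached with so few irregular steps is at most
\[ L^2\cdot2^J(C_K'L)^J(L^2)^{4\e J}\le L^2\cdot L^{(1+9\e)J}. \]
Each of them has a bounded number of sites. Therefore
\[ \P\big(|\partial A\cap\Lambda|>Cr^{1+9\e}\big)\le Cr^{-18}. \]
For large $R$, the annulus $B(0,2R)\setminus B(0,R)$ is covered by a bounded number of squares $\Lambda$ with side comparable to $R$ and $0\notin10\Lambda$. Lemma \ref{le:annuli} concludes the proof, since $\e$ was arbitrary. \qed

\section{The perimeter for large variance}\label{sec:large}
\subsection{The upper bound}
Fix neighbouring sites $z$ and $z'$. For a free BRW started at $x$, let $g(x)$ be the probability of visiting $z$, and $d(x)$ the probability of visiting $z'$ but not $z$. Le Gall and Lin \cite{LGL} proved that under \eqref{H}, for simple random walk steps in the plane,
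\begin{equation}\label{eq:LGL}
g(x)\sim\frac{2}{\sigma^2|x-z|^2}\qquad\text{as }|x|\to\infty .
\end{equation}
Off $\{z,z'\}$, conditioning on the first generation and using the convexity of $f$,
\[ d=f(1-\av g)-f(1-\av g-\av d)\le f'(1-\av g)\,\av d . \]
By \eqref{eq:LGL}, $f'(1-\av g)=1-(2+o(1))|x-z|^{-2}$. Let $2<a<2\sqrt2$ and $w=|x-z|^{-a}$. Then $\av w=(1+(a^2/4+o(1))|x-z|^{-2})\,w$, so $f'(1-\av g)\av w\le w$ far from $z$. Since $d$ vanishes at infinity, the maximum principle gives $d\le Cw$.

Let $z\ne0$ and $t\ge2$, and put $R=\max(|z|,\sqrt t)$. The probability that $t$ independent BRWs from the origin together visit $z'$ but not $z$ is at most
\begin{equation}\label{eq:free}
t\,d(0)(1-g(0))^{t-1}\le Ct|z|^{-a}e^{-ct/|z|^2}\le CtR^{-a}.
\end{equation}

Now launch the ghosts from $A=A(t)$. If $z'\in A$ and $z\notin A$, and if no ghost visits $z$, then the event in \eqref{eq:free} occurs. Given such an $A$, the ghosts avoid $z$ with probability
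\[ \prod_{x\in A}(1-g(x))\ge c|A|^{-b}\qquad\text{for any fixed }b>2\pi/\sigma^2 . \]
Here we used \eqref{eq:LGL}, the fact that $g<1$ off $z$, and the bound $\sum_{x\in A}|x-z|^{-2}\le\pi\log|A|+C$. Since $\P(|A|>R^3)\le t/R^3$, we obtain
\[ \P(z'\in A,\ z\notin A)\le tR^{-3}+CR^{3b}\,tR^{-a}\le CtR^{-(a-3b)} . \]
For large $\sigma$ we can take $a-3b>2$. Summing over $z$ and $z'$ gives $\overline D\le4-a+3b$. Letting $a\uparrow2\sqrt2$ and $b\downarrow2\pi/\sigma^2$ proves the upper bound in Theorem \ref{th:exp}(ii).

\subsection{The lower bound}
Let $p=2\sqrt2-2$, the positive root of $p^2+4p-4$. Define $\Phi(\xi)=2+\sum_{k\ge1}b_k\xi^k$ by
\[ b_1=1,\qquad (k^2p^2+4kp-4)\,b_k=2\sum_{i=1}^{k-1}b_ib_{k-i}\quad(k\ge2). \]
The coefficient on the left exceeds $2$, so the $b_k$ are positive and bounded by Catalan numbers. Hence $\Phi$ is analytic, increasing and strictly convex on $[0,1/5]$. The function $\varphi(s)=\Phi(\xi e^{-ps})$ solves $\varphi''-4\varphi'+4\varphi=2\varphi^2$. Equivalently, for any $r'>0$,
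\begin{equation}\label{eq:V}
V(x)=\frac{\varphi(\log(|x|/r'))}{\sigma^2|x|^2}\qquad\text{solves}\qquad\frac14\nabla^2V=\frac{\sigma^2}2V^2 .
\end{equation}

\begin{Lemma}\label{le:lap}
Let $\sigma,L\ge2$ and $0<\xi<1/5$, and let $I\subset(0,\infty)$ be compact. Start from a configuration of type $(z,r,y\sigma^2r^2)$ with $y\in I$. Freeze at radius $r'=r/L$, and let $y'\sigma^2r'^2$ be the number of frozen particles. Then, as $r\to\infty$, uniformly in the configuration,
\[ \Big|\E e^{-\Phi(\xi)y'}-e^{-y\Phi(\xi L^{-p})}\Big|\le C_I\frac{\log(\sigma L)}{\sigma^2}+o(1), \]
where $C_I$ depends only on $I$.
\end{Lemma}
\begin{proof}
Translate $z$ to $0$. Fix $\theta\in(1/2,2)$ with $\theta\ne1$, and let $g=\theta V$ on $\{|x|\ge r'-1\}$. The function $\varphi$ is at least $2$, and it is bounded together with its derivatives. By Taylor's formula and \eqref{eq:V}, uniformly on $\{|x|\ge r'\}$ as $r\to\infty$,
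\[ \Delta g\sim\theta\,\sigma^2V^2/2,\qquad \psi(\av g)\sim\theta^2\sigma^2V^2/2 . \]
For large $r$, the product \eqref{eq:Pi} is therefore a supermartingale if $\theta<1$ and a submartingale if $\theta>1$. Remove from it the constant factor due to the particles initially outside $B(0,r)$. What remains lies in $[0,1]$. Its initial value is $\exp(-(\theta+o(1))y\Phi(\xi L^{-p}))$, and its final value is
\[ \exp\big(-(\theta+o(1))\Phi(\xi)y'\big)\prod_{x\in F}(1-g(x)), \]
where $F$ is the set of sites outside $B(0,r')$ at which the other particles and their descendants settle.

We have $\E|F|\le y\sigma^2r^2$ and $g\le C\sigma^{-2}|x|^{-2}$, with $C$ absolute. Splitting at $|x|=\sigma r$,
\[ \E\sum_{x\in F}g(x)\le\frac{C\log(\sigma L)}{\sigma^2}+\frac{Cy}{\sigma^2}. \]
The product over $F$ lies between $1-\sum_Fg$ and $1$. Apply optional stopping, let $r\to\infty$, and then let $\theta\to1$ from each side.
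\end{proof}

We now turn these Laplace transforms into a lower bound on a probability. By strict convexity we can choose $0<\xi_0<\xi_1<\xi_2<\xi_3<1/5$, with $\xi_0$ close to $\xi_1$, and then $\omega$, so that $\lambda_i=\Phi(\xi_i)$ satisfy
\begin{equation}\label{eq:omega}
\frac{\lambda_2-\lambda_1}{\lambda_3-\lambda_0}<\omega<\frac{\xi_2-\xi_1}{\xi_3-\xi_0}.
\end{equation}
Set
\[ H(y)=e^{-\lambda_1y}-e^{-\lambda_2y}-\omega\big(e^{-\lambda_0y}-e^{-\lambda_3y}\big). \]
Then $H\le1$ and $H(0)=0$. The first inequality in \eqref{eq:omega} gives $H'(0)<0$, and $H$ is negative for large $y$. So $H\le\1_I$ on $[0,\infty)$ for an absolute compact interval $I\subset(0,\infty)$ of positive length.

Since $\Phi(\xi L^{-p})=2+\xi L^{-p}+O(L^{-2p})$, Lemma \ref{le:lap} gives, for $y\in I$,
\[ \P(y'\in I)\ge\E H(y')\ge ye^{-2y}\big[\xi_2-\xi_1-\omega(\xi_3-\xi_0)\big]L^{-p}-CL^{-2p}-C\frac{\log(\sigma L)}{\sigma^2}-o(1), \]
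with $C$ absolute. The bracket is positive by the second inequality in \eqref{eq:omega}. Hence there is an absolute $c_*\in(0,1)$ such that
\begin{equation}\label{eq:step}
\P(y'\in I)\ge c_*L^{-p}
\end{equation}
whenever $y\in I$, $L$ is large, $\sigma\ge\sigma_1(L)$ and $r\ge r_*(\nu,L)$. We take $r_*\ge2$.

For large $t$, there are at least $ct$ sites $z$ for which $r=|z|+1/2$ satisfies $t/(\sigma^2r^2)\in I$. For each of them, $t\1_0$ is of type $(z,r,t)$. Apply \eqref{eq:step} $J$ times, where $r_*\le rL^{-J}<Lr_*$. With probability at least $(c_*L^{-p})^J$ we reach a configuration of type $(z,s,N)$ with $2\le s\le C$ and $1\le N\le C$.

With further probability at least $\nu(0)^C>0$, all the remaining topplings are childless. Then $z$ stays empty while $B(z,s)$ contains an occupied site, so $\partial A(t)$ meets $B(z,s)$. Summing over $z$ gives $\E|\partial A(t)|\ge ct\,(c_*L^{-p})^J$. Since $L^J$ is comparable to $\sqrt t$,
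\[ \underline D\ge2-p-\frac{\log(1/c_*)}{\log L}=4-2\sqrt2-\frac{\log(1/c_*)}{\log L}. \]
Choosing $L$ large in terms of $\e$ completes the proof of Theorem \ref{th:exp}. \qed

\end{document}
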